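\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conv}[thm]{Convention}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\phi{\varphi}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\len}{\operatorname{len}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\Far}{\mathrm{Far}}
\newcommand{\Near}{\mathrm{Near}}

\title{Ping-pong in $\Out(F_N)$ with a sharp uniform exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $N\ge3$ and let $\phi,\psi\in\Out(F_N)$ be iwips which generate a subgroup that is not virtually cyclic. We prove that, after possibly exchanging $\phi$ and $\psi$, the group $\langle\phi,\psi^n\rangle$ is free of rank two and purely iwip for every $n\ge CN^2$, where $C$ is an absolute constant. This group is convex cocompact, and it is purely hyperbolic if $\phi$ and $\psi$ are hyperbolic. The order $N^2$ is optimal, even if both generators are raised to powers.
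\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Two independent pseudo-Anosov mapping classes have powers that generate a free, purely pseudo-Anosov group. Fujiwara \cite{Fu} showed that the necessary exponents are bounded in terms of the surface alone. In this paper we prove such a bound for $\Out(F_N)$ and determine its order of growth in $N$.

An element of $\Out(F_N)$ is an \emph{iwip} if none of its positive powers preserves the conjugacy class of a proper free factor. It is \emph{hyperbolic} if none of its positive powers fixes a non-trivial conjugacy class. Two iwips are \emph{independent} if the group they generate is not virtually cyclic. Kapovich and Lustig \cite[Theorem~1.1]{KL} proved that for independent hyperbolic iwips $\phi,\psi$ there are $m,n\ge1$ such that $\langle\phi^m,\psi^n\rangle$ is free of rank two and all of its non-trivial elements are hyperbolic iwips. Their exponents come from North-South dynamics and depend on $\phi$ and $\psi$.

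Let $\lambda(\phi)$ be the stretch factor of an iwip $\phi$, and put $\lambda_{\max}(\phi)=\max\{\lambda(\phi),\lambda(\phi^{-1})\}$. Our main result, proved in Section~\ref{sec:pp}, is the following.

\begin{thm}\label{thm:A}
There is an absolute constant $C$ with the following property. Let $N\ge3$ and let $\phi,\psi\in\Out(F_N)$ be independent iwips, named so that $\lambda_{\max}(\phi)\le\lambda_{\max}(\psi)$. Let $|n|\ge CN^2$ and $\Gamma=\langle\phi,\psi^n\rangle$. Then:
\begin{enumerate}
\item $\Gamma$ is free of rank two and convex cocompact, that is, its orbit maps to the free factor complex are quasi-isometric embeddings. In particular, every non-trivial element of $\Gamma$ is an iwip.
\item If $\psi$ is hyperbolic, then so is every element of $\Gamma$ that is not conjugate in $\Gamma$ to a power of $\phi$.
\end{enumerate}
\end{thm}

Note that $\phi$ is not raised to a power at all. Passing to a subgroup and applying \cite[Theorem~1.1]{DT}, which says that a convex cocompact, purely hyperbolic subgroup has a word-hyperbolic preimage in $\operatorname{Aut}(F_N)$, we obtain:

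\begin{cor}\label{cor:A}
Let $N\ge3$ and let $\phi,\psi\in\Out(F_N)$ be independent hyperbolic iwips. For all $m,n\ge CN^2$ the group $\langle\phi^m,\psi^n\rangle$ is free of rank two, all of its non-trivial elements are hyperbolic iwips, and the associated extension of $F_N$ is word-hyperbolic.
\end{cor}

The quadratic order cannot be improved (see Section~\ref{sec:sharp}):

\begin{thm}\label{thm:B}
For every $N\ge9$ there are independent, conjugate, hyperbolic iwips $\phi,\psi\in\Out(F_N)$ such that, whenever $m,n\ge1$ and $m+n<(N-1)(N-8)/2$, the commutator of $\phi^m$ and $\psi^n$ fixes a primitive conjugacy class.
\end{thm}

For these $m,n$ the commutator is neither an iwip nor hyperbolic, so the conclusion of the Kapovich--Lustig theorem fails. Hence the best uniform bound on the exponents in that theorem lies between $(N-1)(N-8)/4$ and $CN^2$. We have not tried to compute $C$. For three or more generators there is no uniform bound (Remark~\ref{rem:three}).

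The purely hyperbolic part of the Kapovich--Lustig theorem goes back to Bestvina, Feighn and Handel \cite{BFH}. The theorem can also be derived from the hyperbolic complexes of Bestvina and Feighn \cite{BF10,BF14}. It was strengthened to convex cocompactness in \cite{DT} and extended to other classes of generators by Ghosh \cite{Gh} and Uyanik \cite{Uy}. In all of these results the exponents depend on the generators, and we know of no published bound for iwips that depends only on $N$. For linearly growing elements Bering \cite{Be} found a uniform exponent for freeness. Handel and Mosher \cite{HM} used iterated edges of train track maps to get uniform estimates in free splitting complexes. Fujiwara's theorem applies to any acylindrical action on a hyperbolic graph, with an exponent that depends on the constants of hyperbolicity and acylindricity. Our proof uses neither property.

We attach to an iwip an integer-valued height function on $F_N$-trees, which increases by one under the iwip. All error terms are $O(N^2)$, and the main source of this order is Wielandt's bound for primitive matrices. In Section~\ref{sec:height} we show that two height functions interact like projections to two lines in a tree. In Section~\ref{sec:overlap} we show that for independent iwips these lines overlap for at most $O(N^2)$ periods of the faster one. In Section~\ref{sec:short} we show that two roses which share a short conjugacy class have nearly the same height. Ping-pong then gives Theorem~\ref{thm:A}.

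Several ideas are borrowed. The use of the joint Whitehead graph of two laminations, and of an inequality of Behrstock type, follows Algom-Kfir \cite{AK}. Bounding overlaps by commutators, and raising only the faster generator to a power, are ideas from \cite{Fu}. The count in Lemma~\ref{lem:count} is a discrete version of an argument for systems of isometries \cite{Ga}. The examples for Theorem~\ref{thm:B} imitate the slowly mixing pseudo-Anosov maps of Gadre and Tsai \cite{GT}.

\section{Trees, Whitehead graphs and laminations}

\begin{conv}
Throughout, $F=F_N$ with $N\ge3$, and implied constants are absolute. We write $s\lesssim t$ if $s\le t+O(N^2)$, and $s\approx t$ if $s\lesssim t\lesssim s$. We write $s\ll t$ if $s\le t-CN^2$ for a sufficiently large absolute constant $C$, which may depend on the constants introduced before it. If a hypothesis contains $O(N^2)$, the constant in the conclusion may depend on the constant in the hypothesis.
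\end{conv}

\subsection{Trees and boxes}
A \emph{tree} is a simplicial tree with a free minimal action of $F$, up to equivariant isomorphism. Vertices of valence two are allowed, and edges have length one unless stated otherwise. We write $|X|$ for the number of edges of $X/F$. A \emph{natural edge} is a maximal segment whose interior vertices have valence two. There are at least $2$ and at most $3N-3$ orbits of natural edges. A \emph{rose} is the Cayley tree of a basis. The group $\Out(F)$ acts on trees with finite stabilizers, by $\|c\|_{gX}=\|g^{-1}c\|_X$ on translation lengths. The ends of every tree are identified with $\partial F$, so a \emph{line}, that is, a pair of distinct ends, is realized in every tree. A \emph{word} in $X$ is an $F$-orbit of unoriented finite geodesic edge paths. A \emph{turn} is a word of length two.

A \emph{box} is a pair $(A,B)$ of disjoint non-empty closed subsets of $\partial F$. Lines are boxes. The \emph{bridge} of the box in $X$ is the union of the edges that separate $A$ from $B$. It is a segment, possibly empty or infinite. The box \emph{reads} a word if its bridge contains a representative of that word. It is \emph{$X$-null} if its bridge in $X$ is empty, that is, if some line with both ends in $A$ meets some line with both ends in $B$. The \emph{shadow box} of an oriented edge path consists of the ends behind its first edge and the ends beyond its last edge.

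A \emph{cut} is the partition of $\partial F$ defined by an edge of some tree. A box $(A,B)$ is \emph{carried} by a cut $P$ if no $F$-translate of $P$ separates $A$ from $B$. Thus an $X$-null box is carried by every edge of $X$.

Let $q:X\to Y$ be an equivariant map, linear on edges, where $X$ and $Y$ may have arbitrary edge lengths. Let $\beta(q)$ be the total length of the images of the edges of $X/F$. By bounded backtracking \cite[Lemma~3.1]{GJLL}, the image of any line of $X$ lies within $\beta(q)$ of the corresponding line of $Y$.

\begin{lem}\label{lem:bbt}
\begin{enumerate}
\item The bridge in $Y$ of an $X$-null box has length at most $2\beta(q)$.
\item Suppose $q$ is isometric on a line $\ell$. If a segment of $\ell$ lies in the bridge of a box in one of $X,Y$, then after removing length $\beta(q)$ from each end it lies in the bridge in the other.
\end{enumerate}
\end{lem}

\begin{proof}
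(1) If two lines meet in $X$, the image of a common point is within $\beta(q)$ of both lines in $Y$.

(2) Let $\xi,\xi'$ be the ends of $\ell$ and let $a$ be another end. The projection of $a$ to $\ell$ in $X$ lies on both lines $(a,\xi)$ and $(a,\xi')$. Its image is therefore within $\beta(q)$ of the projection of $a$ to $\ell$ in $Y$. A segment of $\ell$ lies in the bridge of $(A,B)$ exactly when it separates the projections of $A$ from those of $B$.
\end{proof}

\subsection{Whitehead graphs and unzipping}
A set of turns defines a \emph{Whitehead graph} at each vertex $v$ of $X$. Its vertices are the directions at $v$ and its edges are the given turns. We call the set \emph{blocking} if all of these graphs are connected and have no cut vertex. We need the following form of Whitehead's lemma.

\begin{lem}\label{lem:wh}
Let $P$ be a cut and $X$ a tree. At some vertex of $X$ the directions, with at most one exception, split into two non-empty sets $\Delta_1,\Delta_2$ such that no box carried by $P$ reads a turn from $\Delta_1$ to $\Delta_2$. In particular, every blocking set contains a turn that is read by no box carried by $P$.
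\end{lem}

\begin{proof}
Call an oriented edge \emph{mixed} if there are ends beyond it on both sides of $P$. By compactness, only finitely many edges pointing away from a base vertex are mixed. Let $v$ be the terminal vertex of an outermost one, or the base vertex if there is none. Divide the outgoing directions at $v$ according to the side of $P$ on which their ends lie. Both sides occur, and $P$ separates any box whose bridge contains a turn at $v$ between the two classes.
\end{proof}

Suppose the directions at $v$ consist of an edge $d$ and two non-empty sets $\Delta_1,\Delta_2$. To \emph{unzip}, split $v$ and $d$ into two copies and attach $\Delta_i$ to the $i$-th copy, equivariantly. This gives a tree $X'$ with $|X'|=|X|+1$ and a simplicial fold $X'\to X$. The fold is isometric on every line that crosses no turn from $\Delta_1$ to $\Delta_2$. We unzip \emph{along} a set of lines if the fold is isometric on all of them. This is possible whenever the Whitehead graphs of the turns they cross are connected but not blocking. A composition $q:X'\to X$ of such folds has $\beta(q)=|X'|$.

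\subsection{Train tracks and laminations}
Let $\phi$ be an iwip and $\lambda=\lambda(\phi)$. By \cite{BH}, $\phi$ has a train track representative $f$ on a graph without vertices of valence one or two, and the transition matrix of $f$ is primitive. Let $G_0$ be the universal cover of this graph and put $G_t=\phi^tG_0$ for $t\in\Z$. The \emph{PF metric} on $G_t$ is the Perron--Frobenius metric of covolume $\lambda^t$. For $s>t$, the map $f^{s-t}$ lifts to a map $G_s\to G_t$ that is isometric on edges in these metrics.

The attracting lamination $\Lambda=\Lambda_\phi$ consists of the lines, called \emph{leaves}, whose finite subpaths all occur in iterates $f^k(e)$ of edges. The maps $G_s\to G_t$ are isometric on leaves. A \emph{$\Lambda$-word} in a tree is a word read by a leaf. We use two results from \cite[Proposition~2.4 and Theorem~2.14]{BFH}.
\begin{itemize}
\item[(L1)] No leaf has both ends in the boundary of a finitely generated subgroup of infinite index. Hence leaves are not periodic, and in every tree $\Lambda$ crosses all edges and has connected Whitehead graphs.
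\item[(L2)] The stabilizer of $\Lambda$ in $\Out(F)$ is virtually cyclic.
\end{itemize}
Also $\Lambda_\phi\ne\Lambda_{\phi^{-1}}$. By (L2), the four laminations of two independent iwips and their inverses are distinct.

\begin{lem}\label{lem:rec}
There is $k_0=O(N^2)$ such that $\lambda^{k_0}\ge N$ and the following hold in the PF metric on $G_0$. Every edge has length at least $\lambda^{-k_0}$. For every integer $k\ge0$, each leaf segment of length at least $\lambda^{k+3k_0}$ contains a translate of each leaf segment of length at most $\lambda^k$.
\end{lem}

\begin{proof}
By Wielandt's bound, $f^k(e)$ crosses every edge once $k\ge(3N-3)^2$. Let $T_j$ be the set of turns crossed by the paths $f^i(e)$ with $i\le j$. Then $T_{j+1}=T_1\cup Df(T_j)$. This sequence increases, so it stabilizes after $O(N^2)$ steps. Hence for some $k_0=O(N^2)$ each $f^{k_0}(e)$ crosses all edges and all turns of $\Lambda$. Taking for $e$ a shortest edge gives the first two claims.

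Every leaf is a concatenation of paths $f^{k+k_0}(e)$, each of length at least $\lambda^k$. So a leaf segment of length at most $\lambda^k$ lies in the $f^{k+k_0}$-image of a turn of $\Lambda$, and hence occurs in every $f^{k+2k_0}(e)$. Every leaf segment of length at least $2\lambda^{k+2k_0}$ contains one of the latter paths.
\end{proof}

We will constantly use the consequence that any fixed polynomial in $N$ is at most $\lambda^{O(N^2)}$.

\section{Height functions}\label{sec:height}

Fix $\phi$, $\lambda$, $\Lambda$ and $G_t$ as above. For a box $Q$, let $\len_t(Q)$ be the supremum of the PF lengths of the leaf segments in its bridge in $G_t$.

\begin{defn}
The \emph{height} of $Q$ is
\[
h(Q)=h_\phi(Q)=\sup\{t\in\Z:\len_t(Q)\ge10\lambda^t\}\in\Z\cup\{\pm\infty\}.
\]
The height of a non-trivial conjugacy class is the height of its axis. The height $h(Y)$ of a tree is the supremum of the heights of $Y$-null boxes. The height $h(P)$ of a cut is the supremum of the heights of the boxes it carries.
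\end{defn}

Applying $\phi$ increases all heights by one. Replacing $G_0$ by some $G_t$ adds a constant to $h$, and we allow ourselves to do this.

By Lemma~\ref{lem:bbt}(2), $\len_s$ and $\len_t$ differ by at most $2\lambda^s$ when $s>t$. Therefore
\begin{equation}\label{eq:len}
\begin{cases}
\len_t(Q)<10\lambda^t&\text{if }t>h(Q),\\
8\lambda^{h(Q)}\le\len_t(Q)\le12\lambda^{h(Q)+1}&\text{if }t\le h(Q).
\end{cases}
\end{equation}
In particular $h(G_t)<t$. By Lemma~\ref{lem:rec}, replacing $\lambda^{-t}\len_t$ by a count of edges changes it by a factor $\lambda^{O(N^2)}$.

The next proposition says that heights above $h(Y)$ can be measured in $Y$, however far $Y$ is from the trees $G_t$.

\begin{prop}\label{prop:gauge}
For every tree $Y$ the height $h(Y)$ is finite. Moreover there is $\rho\ge1$ such that, with $n_Y(s)=\rho\lambda^{s-h(Y)}$, the following hold whenever $h(Y)\le s\ll s'$.
\begin{enumerate}
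\item Every box of height at least $s'$ reads in $Y$ every $\Lambda$-word of length at most $n_Y(s)$.
\item Every box that reads in $Y$ a $\Lambda$-word of length at least $n_Y(s')$ has height at least $s$.
\item Every $\Lambda$-word in $Y$ of length at least $n_Y(s')$ contains every $\Lambda$-word of length at most $n_Y(s)$.
\end{enumerate}
\end{prop}

\begin{proof}
Lemma~\ref{lem:bbt}(1), for any map $Y\to G_0$, shows that $h(Y)<+\infty$. Fix an integer $t>h(Y)$, and apply $\phi^{-t}$ to assume $t=0$.

A \emph{block} is an edge path in a leaf in $G_0$ whose PF length lies in $[10,11)$. The shadow box of a block $\sigma$ has height at least $0$, so its bridge in $Y$ contains an edge $e(\sigma)$. Choose these edges equivariantly. Suppose that $\sigma$ precedes $\sigma'$ on a leaf, without overlap. Then $e(\sigma)$ and $e(\sigma')$ lie on that leaf in $Y$. Writing $E(\cdot)$ for the set of ends behind a path, we have
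\[
E(\sigma)\subseteq E(e(\sigma))\subseteq E(\text{last edge of }\sigma)\subsetneq E(\sigma')\subseteq E(e(\sigma')).
\]
So $e(\sigma)$ strictly precedes $e(\sigma')$. These inclusions and their reverses also give two facts. If the bridge of a box in $G_0$ contains $\sigma$ and $\sigma'$, then its bridge in $Y$ contains $[e(\sigma),e(\sigma')]$. If its bridge in $Y$ contains $[e(\sigma),e(\sigma')]$, then its bridge in $G_0$ contains the segment between $\sigma$ and $\sigma'$.

Let $\rho\ge1$ be the largest distance between the midpoints of $e(\sigma)$ and $e(\sigma')$ for adjacent blocks on a leaf. There are only finitely many orbits of such pairs. Divide a leaf into blocks $\sigma_i$ and put $e_i=e(\sigma_i)$. For $i<j$ we have
\begin{equation}\label{eq:blocks}
\rho\,\big(\lambda^{-O(N^2)}(j-i)-2\big)\le d_Y(e_i,e_j)\le\rho\,(j-i).
\end{equation}
The upper bound is clear. For the lower bound, use Lemma~\ref{lem:rec} to find non-overlapping translates of a pair realizing $\rho$ between $\sigma_i$ and $\sigma_j$. The corresponding segments of $Y$ lie between $e_i$ and $e_j$ and do not overlap.

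Let $k\ge0$ and $k'\gg k$. By the upper bound, a $\Lambda$-word $\omega'$ of length at least $\rho\lambda^{k'}$ contains some $[e_i,e_j]$ with $j-i\ge\lambda^{k'}-3$. By \eqref{eq:len}, a box reading $\omega'$ has height at least $k$. By the lower bound, a $\Lambda$-word $\omega$ of length at most $\rho\lambda^k$ lies in a segment $[e_a,e_b]$, on some leaf, with $b-a\le\lambda^{k+O(N^2)}$. By Lemma~\ref{lem:rec}, a translate of $\sigma_a\cdots\sigma_b$ occurs between $\sigma_i$ and $\sigma_j$. Hence $\omega'$ contains $\omega$. By \eqref{eq:len} and Lemma~\ref{lem:rec}, such a translate also occurs in the $G_0$-bridge of any box of height at least $k'$. Hence such a box reads $\omega$.

If $h(Y)=-\infty$, all this holds for every $t$. Then every box of height at least $0$ has an infinite bridge in $Y$, which is false for the shadow box of a block. So $h(Y)$ is finite, and taking $t=h(Y)+1$ proves (1)--(3).
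\end{proof}

\begin{cor}\label{cor:basic}
Let $Y$ be a tree and $k\ge0$.
\begin{enumerate}
\item If $P$ is an edge of $Y$, then $h(Y)\le h(P)\lesssim h(Y)$.
\item If there is a map $q:X\to Y$ with $\beta(q)\le\lambda^k$, then $h(X)\lesssim h(Y)+k$.
\item If $c\ne1$ and $\|c\|_Y\le\lambda^k$, then $h(c)\lesssim h(Y)+k$.
\end{enumerate}
\end{cor}

\begin{proof}
We use Proposition~\ref{prop:gauge}(1). Part (1) holds because $P$ is a $\Lambda$-word of length one. Part (2) follows from Lemma~\ref{lem:bbt}(1). If (3) failed, the axis of $c$ would read all $\Lambda$-words of length $p=2\|c\|_Y$. A leaf would then have at most $p$ oriented subwords of length $p$. By the Morse--Hedlund theorem it would be periodic, contrary to (L1).
\end{proof}

We now compare two iwips. If their laminations are distinct, then in any tree the lengths of their common words are bounded, by Proposition~\ref{prop:gauge}(3).

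\begin{lem}\label{lem:sep}
Let $\Lambda,\Lambda'$ be attracting laminations of iwips, and suppose their common words in $X$ have length at most $m$. Then $X$ can be unzipped along $\Lambda\cup\Lambda'$ to a tree in which the turns of $\Lambda\cup\Lambda'$ are blocking. For every tree $Z$, some $\Lambda$-word or $\Lambda'$-word of length at most $8Nm$ in $X$ is read by no $Z$-null box.
\end{lem}

\begin{proof}
Let $X'$ be obtained by unzipping along $\Lambda\cup\Lambda'$. Both laminations cross each natural edge of $X'$, so its image in $X$ is a common word. Thus $|X'|\le3Nm$, and unzipping ends with a tree $X'$ in which the turns are blocking. By Lemma~\ref{lem:wh}, one of these turns is read by no $Z$-null box. Extend it along a leaf by $3Nm$ edges on each side and map the result to $X$. By Lemma~\ref{lem:bbt}(2), any box that reads this word in $X$ reads the turn in $X'$.
\end{proof}

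\begin{prop}[Four corners]\label{prop:corners}
Let $h,h'$ be the height functions of two iwips, and let $s,t\in\mathbb R$. There do not exist four trees $X_{\pm\pm}$ with
\[
h(X_{-\pm})\ll s\ll h(X_{+\pm})\qquad\text{and}\qquad h'(X_{\pm-})\ll t\ll h'(X_{\pm+}).
\]
\end{prop}

\begin{proof}
Suppose they exist. We work with words in $X=X_{--}$, where Proposition~\ref{prop:gauge} gives functions $n_X,n'_X$ for the two laminations $\Lambda,\Lambda'$. By symmetry we may assume $n_X(s)\le n'_X(t)$.

The $X_{++}$-null boxes read all $\Lambda$-words and all $\Lambda'$-words of length at most $8Nn_X(s)$. By Lemma~\ref{lem:sep}, there is a common word $\omega$ of length $\lceil n_X(s)\rceil$. Some $X_{-+}$-null box $Q$ has $h'(Q)\gg t$, so it reads $\omega$. Then $h(Q)\gtrsim s$ by Proposition~\ref{prop:gauge}(2). This contradicts $h(Q)\le h(X_{-+})\ll s$.
\end{proof}

\begin{cor}\label{cor:inv}
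After adding a constant to $h_{\phi^{-1}}$, we have $h_{\phi^{-1}}(X)\approx-h_\phi(X)$ for all trees $X$.
\end{cor}

\begin{proof}
The sum $h_\phi+h_{\phi^{-1}}$ is $\phi$-invariant. Suppose its value at $Y$ is $\gg$ its value at $X$. After translating $Y$ by a power of $\phi$, both heights of $Y$ are $\gg$ those of $X$. For large $i$, the trees $X$, $Y$, $\phi^iX$ and $\phi^{-i}X$ then contradict Proposition~\ref{prop:corners}.
\end{proof}

From now on we always normalize $h_{\phi^{-1}}$ in this way.

\section{Independent iwips have short overlaps}\label{sec:overlap}

\begin{conv}\label{conv:ab}
In this section $\phi,\psi$ are independent iwips. Apply Lemma~\ref{lem:sep} in a fixed tree to the four pairs $(\Lambda_{\phi^{\pm1}},\Lambda_{\psi^{\pm1}})$. By Proposition~\ref{prop:gauge}(1) and Corollary~\ref{cor:inv}, the smaller of $|h_\phi|$ and $|h_\psi|$ is bounded on the set of all trees. We can therefore define integers
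\[
a_\pm=\limsup_{h_\psi(X)\to\pm\infty}h_\phi(X),\qquad
b_\pm=\limsup_{h_\phi(X)\to\pm\infty}h_\psi(X).
\]
\end{conv}

Thus there are trees with $h_\psi=b_+$ and $h_\phi$ arbitrarily large, and similarly in the other three cases. We call them \emph{remote} trees. One may think of $[b_-,b_+]$ as the projection of the axis of $\phi$ to the axis of $\psi$.

\begin{lem}\label{lem:arms}
\begin{enumerate}
\item If $h_\psi(X)\gg\max(b_+,b_-)$ then $h_\phi(X)\approx a_+$. If $h_\psi(X)\ll\min(b_+,b_-)$ then $h_\phi(X)\approx a_-$. The same holds with the roles of $\phi$ and $\psi$ exchanged.
\item If $b_-\ll u\ll b_+$ and $h_\psi(X)\ll u\ll h_\psi(Y)$, then $h_\phi(X)\lesssim h_\phi(Y)$.
\end{enumerate}
\end{lem}

\begin{proof}
If either statement fails, we find four corners as in Proposition~\ref{prop:corners}. In both cases two of them are remote trees with $h_\phi\to\pm\infty$. For (1), the other two are $X$ and a remote tree with $h_\phi=a_+$, respectively $a_-$. For (2), they are $X$ and $Y$.
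\end{proof}

The goal of this section is the following.

\begin{prop}\label{prop:overlap}
If $\lambda_{\max}(\phi)\le\lambda_{\max}(\psi)$, then $b_+\approx b_-$.
\end{prop}

We first replace $h=h_\psi$ by an exact invariant that depends only on short words of the laminations. Let $z$ be a tree without vertices of valence two. The \emph{local data} of $\psi$ at $z$ are the sets $\cT^\pm(z)$ of turns crossed by $\Lambda_{\psi^{\pm1}}$, together with the least number $r(z)$ such that every $\Lambda_\psi$-word of length $r(z)$ contains all turns of $\cT^+(z)$. Let $\cS$ be the set of those $z$ for which $\cT^+(z)\cup\cT^-(z)$ is blocking and $r(z)\le r_0$. By Lemma~\ref{lem:sep} we can fix $r_0$ so that $\cS\neq\emptyset$. The set $\cS$ is $\psi$-invariant, so it contains trees of every height.

\begin{lem}\label{lem:finite}
The set $\cS$ contains only finitely many trees of each height.
\end{lem}

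\begin{proof}
It suffices to consider $z\in\cS$ with $h(z)=-1$. Fix a tree $Y$ with $h(Y)\ll0$. By Corollary~\ref{cor:inv} and Proposition~\ref{prop:gauge}(1), the $Y$-null boxes read all turns of $\cT^-(z)$. By Lemma~\ref{lem:wh} they do not read all turns of $\cT^+(z)$. So the shadow box of any $\Lambda_\psi$-word of length $r_0$ in $z$ has a non-empty bridge in $Y$.

Fix a leaf in the train track tree $G_0$ of $\psi$ and a block $\sigma$ on it. By Lemma~\ref{lem:rec}, the leaf contains non-overlapping translates $\gamma_i\sigma$, $i\in\Z$, with bounded gaps and $\gamma_0=1$. The elements $\gamma_i^{-1}\gamma_{i+1}$ form a finite set, which generates a subgroup of finite index by (L1).

Let $e=e(\sigma)$ be an edge of $z$ as in the proof of Proposition~\ref{prop:gauge}. If the segment between $\gamma_ie$ and $\gamma_{i+1}e$ has length at least $jr_0$, then it contains $j$ non-overlapping words of length $r_0$. These give $j$ distinct edges in the $Y$-bridge of the shadow box of the segment spanned by $\gamma_i\sigma$ and $\gamma_{i+1}\sigma$. That bridge is finite and does not depend on $z$. So our finitely many generators move $e$ by amounts bounded independently of $z$. Hence every element of $F$ has translation length in $z$ bounded independently of $z$. Only finitely many trees without vertices of valence two satisfy such bounds.
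\end{proof}

For $z\in\cS$ and a tree $x$, put $\epsilon(z,x)=1$ if every turn of $\cT^+(z)$ is read by some $x$-null box, and $\epsilon(z,x)=0$ otherwise. If $h(x)\gg h(z)$ then $\epsilon(z,x)=1$ by Proposition~\ref{prop:gauge}(1). If $h(x)\ll h(z)$ then $\epsilon(z,x)=0$, as in the proof just given. So the sum in
\begin{equation}\label{eq:H}
H(x)-H(x')=\sum_{z\in\cS}\big(\epsilon(z,x)-\epsilon(z,x')\big)
\end{equation}
is finite, and this formula defines a function $H$ on trees, up to an additive constant. The difference $H(\psi x)-H(x)$ is constant. Moreover $H(x)>H(x')$ whenever $h(x)\gg h(x')$, since all terms are then non-negative and some term is positive.

\begin{proof}[Proof of Proposition~\ref{prop:overlap}]
By Corollary~\ref{cor:inv} and Lemma~\ref{lem:arms}(1), inverting $\phi$ or $\psi$ does not affect the claim. So we may assume that $\lambda(\psi)=\lambda_{\max}(\psi)\ge\lambda(\phi)$ and $b_+\ge b_-$. Shift $h=h_\psi$ so that $b_\pm\approx\pm D$, and suppose that $D\gg0$.

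\smallskip
\emph{Step 1: $\phi$ moves slowly through the overlap.}
Let $Y_t=\phi^tY_0$ be the train track trees of $\phi$. For $k\ge0$, the map $q:Y_{t+k}\to Y_t$ has $\beta(q)\le\lambda(\psi)^{k+O(N^2)}$ when edges have length one. By Corollary~\ref{cor:basic}(2),
\[
h(Y_{t+k})\lesssim h(Y_t)+k.
\]
By Lemma~\ref{lem:arms}(1), $h(Y_t)\approx\pm D$ as $t\to\pm\infty$. For $|u|\le0.9D$ let $t(u)$ be the least $t$ with $h(Y_t)\ge u$. Then $h(Y_{t(u)})\approx u$, and $t(u')-t(u)\gtrsim u'-u$ for $u'\ge u$. Comparing arbitrary trees with these by Lemma~\ref{lem:arms}(2), we obtain
\[
h(X)\le u,\quad h(X')\ge u'\quad\Longrightarrow\quad h_\phi(X')-h_\phi(X)\gtrsim u'-u
\]
whenever $-0.8D\le u\ll u'\le0.8D$. Now let $|h(z)|\le D/2$. Comparing $z$ with $\phi^{\pm1}z$ and with remote trees gives
\begin{equation}\label{eq:slow}
h(\phi^{\pm1}z)\approx h(z),\qquad a_-+D/4\le h_\phi(z)\le a_+-D/4.
\end{equation}

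\emph{Step 2: $\phi$ and $\psi$ have the same local data at $z$ if $|h(z)|\le D/2$.}
Let $\omega$ be a longest common word of $\Lambda_\phi$ and $\Lambda_\psi$ in $z$. Apply Lemma~\ref{lem:sep} with $Z$ a remote tree that has $h_\psi(Z)=b_+$ and $h_\phi(Z)$ very large. The word that is not read must be a $\Lambda_\psi$-word. So Proposition~\ref{prop:gauge}(1) gives $|\omega|\ge n^\psi_z(b_+-O(N^2))$. In the same way $|\omega|\ge n^\phi_z(a_+-O(N^2))$.

Write $r_\phi,r_\psi$ for the values of $r(z)$ for the two iwips. Proposition~\ref{prop:gauge}(3) gives $r_\psi\le n_z^\psi(h_\psi(z)+O(N^2))$, and likewise for $\phi$. Since $b_+\gg h_\psi(z)$ and $a_+\gg h_\phi(z)$, it also shows that $\omega$ contains all $\Lambda_\psi$-words of length $r_\psi$ and all $\Lambda_\phi$-words of length $r_\phi$. So the two laminations cross the same turns. Some $\Lambda_\phi$-word of length $r_\phi-1$ omits one of these turns. It lies in $\omega$, so it is a $\Lambda_\psi$-word, and $r_\psi\ge r_\phi$. By symmetry $r_\psi=r_\phi$. The same argument with $a_-$ and $b_-$ shows that $\Lambda_{\phi^{-1}}$ and $\Lambda_{\psi^{-1}}$ cross the same turns.

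\smallskip
\emph{Step 3: a finite group of commutators.}
The local data of $\phi$ are $\phi$-equivariant. By Step 2 and \eqref{eq:slow}, if $z\in\cS$ and $|h(z)|\le D/3$, then $\phi^{\pm1}z\in\cS$ and $\epsilon(\phi^{\pm1}z,\phi^{\pm1}x)=\epsilon(z,x)$ for all $x$. Suppose $|h(x)|,|h(x')|\le D/4$. Only trees $z$ with $|h(z)|\le D/3$ contribute to \eqref{eq:H}, for the pair $x,x'$ or for the pair $\phi x,\phi x'$. So $H(\phi x)-H(x)$ is constant for $|h(x)|\le D/4$. It follows that $c=\phi^{-1}\psi^{-1}\phi\psi$ sends each $z\in\cS$ with $|h(z)|\le D/5$ to a tree in $\cS$ with the same value of $H$.

Choose $z_0\in\cS$ of height $0$, and put $\cS_0=\{z\in\cS:H(z)=H(z_0)\}$. All trees of $\cS_0$ have height $\approx0$, so $\cS_0$ is finite. For $0\le j\le2N^2$ the element $\psi^{-j}c\psi^j$ permutes $\cS_0$. Therefore the groups
\[
J_k=\langle\psi^{-j}c\psi^j:0\le j\le k\rangle,\qquad k\le2N^2,
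\]
are finite. Finite subgroups of $\Out(F)$ embed in $GL_N(\Z)$ by \cite{BT}, and hence in $GL_N(\Z/3)$. So they have order less than $2^{2N^2}$, and $J_k=J_{k+1}$ for some $k<2N^2$. Then $\psi$ normalizes $J_k$.

The virtually cyclic group $J_k\langle\psi\rangle$ contains $c\psi^{-1}=\phi^{-1}\psi^{-1}\phi$. Hence $\psi$ and $\phi^{-1}\psi\phi$ have a common non-trivial power, and $\phi$ preserves $\{\Lambda_\psi,\Lambda_{\psi^{-1}}\}$. By (L2), this contradicts independence.
\end{proof}

\section{Short conjugacy classes determine the height}\label{sec:short}

In this section $\phi$ is an iwip, $h^\pm=h_{\phi^{\pm1}}$ and $\lambda_\pm=\lambda(\phi^{\pm1})$. A conjugacy class is \emph{periodic} if a positive power of $\phi$ fixes it. Primitive classes are not periodic. Our goal is:

\begin{prop}\label{prop:short}
If a non-periodic conjugacy class has length at most $2N$ in two roses $X$ and $X'$, then $h^+(X)\approx h^+(X')$.
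\end{prop}

\subsection{Rigid sets of conjugacy classes}
Let $\cB$ be a finite set of non-trivial conjugacy classes. A splitting of $F$ is \emph{relative to $\cB$} if these classes are elliptic in it. We call $\cB$ \emph{rigid} if $F$ has no non-trivial splitting relative to $\cB$ over a trivial or cyclic group. Let $\cL(\cB)$ be the set of axes of the elements in these classes. The \emph{decomposition space} of $\cB$ is the quotient of $\partial F$ in which the two ends of each line of $\cL(\cB)$ are identified.

We use Cashen's relative JSJ theorem \cite{Ca}. Suppose that $F$ has no free splitting relative to $\cB$. Then $F$ has a minimal decomposition relative to $\cB$, with infinite cyclic edge groups, which is bipartite between maximal cyclic and non-cyclic vertex groups. The edge group of every cyclic splitting relative to $\cB$ is conjugate into a cyclic vertex group or a surface (QH) vertex group. If the decomposition is a single vertex that is not a surface, then the decomposition space is connected and has no cut points or cut pairs. Since $N\ge3$, this last conclusion holds for every rigid $\cB$.

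\begin{lem}\label{lem:rigid}
Let $c$ be a non-periodic class and $\cB_k=\{c,\phi c,\dots,\phi^kc\}$. Then $\cB_{4N}$ is rigid.
\end{lem}

\begin{proof}
We first show that the group $\Omega\le\Out(F)$ fixing each class of $\cB_{3N}$ is finite. Let $\tau_i$ be the trace function of $\phi^ic$ on $\operatorname{Hom}(F,SL_2(\C))$, an irreducible variety of dimension $3N$. Some $\tau_j$ with $j\le3N$ is algebraic over $\C(\tau_0,\dots,\tau_{j-1})$. Applying $\phi$ repeatedly, we see that every $\tau_i$ with $i\ge0$ is algebraic over this field. So $\tau_i$ has a finite $\Omega$-orbit. In a Schottky representation only finitely many classes have a given trace, so $\phi^ic$ has a finite $\Omega$-orbit too.

If $\Omega$ is infinite, then for each $k$ an infinite group fixes the classes of $\cB_k$. An orbit of that group in Outer space accumulates at a tree in which $\cB_k$ is elliptic. By compactness, the closure of Outer space contains a tree $T$ in which all $\phi^ic$, $i\ge0$, are elliptic. Then $c$ is elliptic in every $\phi^{-i}T$. By the North-South dynamics of \cite{LL}, $c$ is elliptic in one of the two trees projectively fixed by $\phi$. But the elliptic classes of those trees are periodic \cite{BFH,LL}. So $\Omega$ is finite.

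A free splitting relative to $\cB_{3N}$ would give a twist of infinite order in $\Omega$. So would a one-edge cyclic splitting, unless it is an amalgam with a cyclic side. Hence in the JSJ decomposition relative to $\cB_{3N}$ each cyclic vertex has exactly one edge, and there is a single non-cyclic vertex group. That group has rank $N\ge3$, so it is not a surface vertex, as otherwise a curve on the surface would give such a twist. Killing it maps $F$ onto a free product of non-trivial finite cyclic groups, one for each cyclic vertex. By Grushko's theorem there are at most $N$ cyclic vertices.

Suppose now that $F$ has a one-edge splitting over a trivial or cyclic group relative to $\cB_{4N}$. By the above it has the form $F'*_{\langle d^m\rangle}\langle d\rangle$ with $m\ge2$, and $d$ is primitive by Shenitzer's theorem \cite{Sh}. Its images under $\phi^{-j}$, $0\le j\le N$, are relative to $\cB_{3N}$. So each of the $N+1$ groups $\phi^{-j}\langle d\rangle$ is conjugate to one of at most $N$ vertex groups. Then $d$ is periodic, a contradiction.
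\end{proof}

\begin{lem}\label{lem:count}
Let $\cB$ be rigid and $\cL=\cL(\cB)$. Let $R$ be a tree in which the turns of $\cL$ are blocking and $\cB$ has total length $\nu$. Let $Y$ be another tree, and let $\mathcal W$ be an $F$-invariant set of segments of length $L$ in $Y$, none of which lies in a line of $\cL$. If two lines of $\cL$ meet in $R$, then the bridge between them in $Y$ contains at most $40L\nu^6$ segments of $\mathcal W$.
\end{lem}

\begin{proof}
We have $|R|\le\nu$, and at most $\nu$ lines of $\cL$ pass through any vertex of $R$. Given $\sigma\in\mathcal W$ with an orientation, call a line \emph{left} or \emph{right} if both of its ends lie behind $\sigma$ or beyond $\sigma$, respectively. Let $R_\sigma$ be the subgraph of $R$ formed by the vertices and edges through which both a left and a right line of $\cL$ pass. For a given vertex there are finitely many such $\sigma$, since distinct axes have no common end. As $F$ acts freely on $\mathcal W$, the disjoint union of the $R_\sigma$ over orbit representatives is a finite forest. It suffices to bound the number of its vertices.

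A vertex $v$ of $R_\sigma$ is \emph{singular} if some line $\ell''$ through $v$ is neither left nor right. In that case $\sigma$ lies in the bridge between two lines through $v$, and the projection of $\ell''$ to this bridge meets the interior of $\sigma$. The projection is a point or a segment of $\ell''$, so it does not contain $\sigma$. Hence one of its endpoints is interior to $\sigma$. Counting orbits of vertices, triples of lines and positions of $\sigma$, we find at most $\Sigma=2L\nu^4$ singular vertices in the forest.

At a non-singular vertex the edges of the Whitehead graph are coloured left and right, and both colours occur. Since this graph is connected and has no cut vertex, at least two directions see both colours. So a non-singular vertex has degree at least two in $R_\sigma$. It follows that the forest has at most $\Sigma$ vertices of degree at least three. Removing these and the singular vertices leaves at most $2\Sigma$ arcs. We claim that each arc has at most $8\nu^2$ edges. This gives at most $2\Sigma(8\nu^2+2)\le40L\nu^6$ vertices in all.

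Orient an arc in $R_\sigma$. The \emph{state} of one of its edges is that oriented edge together with the colouring of the lines through it, up to the action of $F$. Choose a point in $Y$ on each of these lines. The colouring is determined by an oriented natural edge of the hull of the chosen points, with those points counted as vertices. So there are at most $2\nu\cdot4\nu$ states. If the claim fails, some $\gamma\ne1$ takes an edge $e$ of the arc to a later edge, preserving the state. The axis $\ell_\gamma$ of $\gamma$ in $R$ is the union of the $\langle\gamma\rangle$-translates of the subarc from $e$ to $\gamma e$.

Extend the colouring of this subarc periodically. Every line of $\cL$ that meets $\ell_\gamma$ then gets a single colour, and each direction leaving $\ell_\gamma$ sees only one colour. Colouring ends accordingly, we partition the complement of the ends of $\ell_\gamma$ in $\partial F$ into two open sets. No line of $\cL$ joins the two sets, and no line of $\cL$ other than $\ell_\gamma$ shares an end with $\ell_\gamma$.

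Both sets are non-empty. Otherwise $\ell_\gamma$ belongs to $\cL$ and is the only line of its colour through $e$. Let $\ell$ be a line of the other colour through $e$. In $Y$ the segment $\sigma$ separates $\ell_\gamma$ from both $\ell$ and $\gamma\ell$. So these two lines project to the same point of $\ell_\gamma$, which is absurd because $\gamma$ translates $\ell_\gamma$.

Thus the images of the two ends of $\ell_\gamma$ disconnect the decomposition space. This contradicts rigidity.
\end{proof}

\subsection{Unzipping along a cut}
The next lemma applies to any iwip, with the notation of Section~\ref{sec:height}.

\begin{lem}\label{lem:unzip}
Let $P$ be a cut, $t\in\Z$ and $k\gg0$, and suppose $t+k\ll h(P)$. Then $G_t$ can be unzipped, along $\Lambda$ and all lines carried by $P$, to a tree $X$ with $h(X)\approx t+k$. Every natural edge of $X$ maps to a leaf segment, and one of them has length at least $\lambda^k/3N$.
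\end{lem}

\begin{proof}
As long as the current tree $X$ has $|X|\le\lambda^k+1$, Corollary~\ref{cor:basic}(2) gives $h(X)\lesssim t+k\ll h(P)$. So a box carried by $P$ reads all turns of $\Lambda$ in $X$. At the vertex given by Lemma~\ref{lem:wh}, no leaf and no line carried by $P$ joins $\Delta_1$ to $\Delta_2$. The exceptional direction exists, because the Whitehead graph of $\Lambda$ is connected. Hence we can unzip. Stop when $|X|$ first reaches $\lambda^k$.

It remains to show $h(X)\gtrsim t+k$. The longest natural edge is a $\Lambda$-word that omits some edge. By Proposition~\ref{prop:gauge}(3) its length, and hence also $5|X|$, is at most $n_X(h(X)+O(N^2))$. Let $Q$ be the shadow box of a leaf segment of length $3|X|$ in $X$. Its bridge has length at most $5|X|$, so $h(Q)\lesssim h(X)$ by Proposition~\ref{prop:gauge}(1). By Lemma~\ref{lem:bbt}(2), its bridge in $G_t$ contains a leaf segment with $|X|\ge\lambda^k$ edges. So $h(Q)\gtrsim t+k$ by \eqref{eq:len}.
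\end{proof}

We write $G_t$ for the train track trees of $\phi$, and $G^-_t$ for those of $\phi^{-1}$.

\begin{lem}\label{lem:key}
Suppose $\lambda_+\le\lambda_-$. If $c$ is non-periodic and $\|c\|_{G_0}\le\lambda_+^{O(N^2)}$, then $h^-(c)\gtrsim0$.
\end{lem}

\begin{proof}
The set $\cB=\{c,\dots,\phi^{4N}c\}$ is rigid by Lemma~\ref{lem:rigid}. Its total length in $G_0$ is $\nu\le\lambda_+^{O(N^2)}\le\lambda_-^{O(N^2)}$. In any tree, $\cL=\cL(\cB)$ crosses all edges and has connected Whitehead graphs. So unzipping $G_0$ along $\cL$ ends with a tree $R$ with $|R|\le\nu$ in which the turns of $\cL$ are blocking. By Corollary~\ref{cor:basic}(2) we have $h^+(R)\lesssim0$, and hence $h^-(R)\gtrsim0$.

Suppose $h^-(c)<s$ for an integer $s\ll0$. No constant below depends on $s$. Put $Y=G^-_s$, and let ``leaf'' refer to $\Lambda_{\phi^{-1}}$. All classes in $\cB$ have $h^-<s$. So in $Y$ the lines of $\cL$ contain no leaf segment with $L$ edges, for some $L\le\lambda_-^{O(N^2)}$. Apply Lemma~\ref{lem:count} to the set of leaf segments with $L$ edges. We obtain $M\le\lambda_-^{O(N^2)}$ which bounds the length of any leaf segment in a line of $\cL$, or in the bridge between two such lines that meet in $R$.

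We claim that
\begin{equation}\label{eq:low}
h^-(w)\lesssim s\quad\text{for all }w\ne1\text{ with }\|w\|_R\le4\nu .
\end{equation}
Choose lines of $\cL$ through the successive edges of the axis of $w$ in $R$, periodically. Joining consecutive lines in $Y$, we see that a fundamental domain of the axis of $w$ in $Y$ is covered by $8\nu+1$ segments, each in one of the lines or bridges above. If this axis has no leaf segment longer than $(16\nu+2)M$, then \eqref{eq:low} follows from \eqref{eq:len}. Otherwise such a leaf segment contains a translate of the fundamental domain. Then $\|w\|_Y\le(8\nu+1)M$, and \eqref{eq:low} follows from Corollary~\ref{cor:basic}(3).

Let $P$ be a non-separating edge of $R/F$. The fundamental group $F'$ of its complement has a basis $x_1,\dots,x_{N-1}$ such that all $x_i$ and $x_ix_j$ have length at most $4\nu$ in $R$. Their axes are carried by $P$, and $h^-(P)\gtrsim0$. Apply Lemma~\ref{lem:unzip} to $\phi^{-1}$ and $P$, with $t=s$, $k\gg0$ and $s+k\ll0$. We get a tree $X$ with $h^-(X)\approx s+k$. By \eqref{eq:low}, the axes of the $x_i$ and $x_ix_j$ do not cross the longest natural edge of $X$. By Serre's lemma, $F'$ is elliptic in the free splitting defined by that edge.

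Since $F'$ is a maximal proper free factor, it is conjugate to the fundamental group of a subgraph of $X/F$. So some non-separating edge of $X/F$ defines an HNN splitting with vertex group $F'$. This splitting is unique, because any two stable letters lie in the same $F'$-double coset up to inversion. Hence $P$ is also an edge of $X$. Corollary~\ref{cor:basic}(1) gives $h^-(P)\approx s+k\ll0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:short}]
Call the class $b$. By Corollary~\ref{cor:inv} we may assume $\lambda_+\le\lambda_-$ and $h^+(X')\le h^+(X)$. Corollary~\ref{cor:basic}(3) gives
\[
h^+(b)\lesssim h^+(X'),\qquad h^-(b)\lesssim-h^+(X).
\]
After applying a power of $\phi$ we have $h^+(X')\approx0$ and $h^+(b)<0$. Then the axis of $b$ in $G_0$ contains no segment of a leaf of $\Lambda_\phi$ with $L$ edges, for some $L\le\lambda_+^{O(N^2)}$. Suppose that $h^+(X)\gg0$. We will show that $\|b\|_{G_0}\le30N^2L$. Then Lemma~\ref{lem:key} gives $h^-(b)\gtrsim0$, a contradiction.

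Let $P$ be any edge of $X$. Unzip $G_0$ to a tree $Z$ by Lemma~\ref{lem:unzip}, with $0\ll k\ll h^+(X)$. The natural edges of length less than $L$ form a forest in $Z/F$. Indeed, an embedded circle made of such edges would give a primitive class $c$ with $\|c\|_{G_0}\le3NL$. It misses the longest natural edge, so $h^-(c)\lesssim h^-(Z)\approx-k$, contrary to Lemma~\ref{lem:key}. Lines carried by $P$ lift isometrically to $Z$. Hence, in $G_0$, any segment of such a line which contains no leaf segment with $L$ edges has length less than $3NL$.

Let $x_1,\dots,x_N$ be the basis of $X$. Since $N\ge3$, the axis of each $x_i$ and each $x_1x_i$ is carried by some edge of $X$. Choose a point $o$ on the axis of $x_1$ in $G_0$. The bridge between the axes of $x_1$ and $x_i$ lies on the axis of $x_1x_i$. So $[o,x_io]$ is covered by five translates of these axes. Therefore a fundamental domain of the axis of $b$ is covered by $10N$ of them. By the previous paragraph, each meets the axis of $b$ in length less than $3NL$. This proves the bound.
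\end{proof}

\section{Ping-pong with a uniform exponent}\label{sec:pp}

Let $\phi,\psi$ be as in Theorem~\ref{thm:A}, and put $h=h_\psi$. By Proposition~\ref{prop:overlap} we can shift $h$ so that $b_+\approx b_-\approx0$.

\begin{lem}\label{lem:pp}
There is $D=O(N^2)$ with the following property. Let $\Far$ be the set of trees with $|h|>D$, and let $\Near$ be its complement. Then $\phi^j(\Far)\subseteq\Near$ for every $j\ne0$, and $h_\phi$ is bounded on $\Far$.
\end{lem}

\begin{proof}
Let $j\ne0$. By (L2), the iwips $\psi$ and $\phi^j\psi\phi^{-j}$ are independent. They have the same stretch factors, and $h\circ\phi^{-j}$ is a height function for the second. Apply Proposition~\ref{prop:overlap} to this pair in both orders, and then Lemma~\ref{lem:arms}(1). We obtain numbers $p,p'$, and $K=O(N^2)$ independent of $j$, such that every tree $X$ satisfies
\begin{equation}\label{eq:cross}
|h(X)-p|\le K\quad\text{or}\quad|h(\phi^{-j}X)-p'|\le K .
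\end{equation}
By Lemma~\ref{lem:arms}(1) for the pair $\phi,\psi$, we may also assume that $|h(X)|\le K$ whenever $|h_\phi(X)|$ is large enough. Substituting such an $X$ in \eqref{eq:cross}, we find $|p|\le2K$ or $|p'|\le2K$. Replacing $j$ by $-j$ exchanges $p$ and $p'$, so we may assume $|p'|\le2K$.

Suppose $|p|>4K$. If $|h(X)|>3K$, then \eqref{eq:cross} for the tree $\phi^jX$ gives $|h(\phi^jX)-p|\le K$, so $|h(\phi^jX)|>3K$. By induction $|h(\phi^{ij}X)|>3K$ for all $i\ge0$. This is impossible, since $|h_\phi(\phi^{ij}X)|\to\infty$.

Hence $|p|\le4K$, and \eqref{eq:cross} proves the first claim for any $D\ge5K$. The second claim follows from Lemma~\ref{lem:arms}(1) once $D\gg0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
We use two graphs whose vertices are the roses. In $\cR_1$, two roses are adjacent if some conjugacy class has length one in both. In $\cR_2$, they are adjacent if some non-trivial class has length at most $2N$ in both. Nielsen moves show that both graphs are connected, and $\Out(F)$ acts on both. By Proposition~\ref{prop:short} there is $L=O(N^2)$ such that $h$ and $h_\phi$ are $L$-Lipschitz on $\cR_1$. If $\psi$ is hyperbolic, then $h$ is also $L$-Lipschitz on $\cR_2$.

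Assume $|n|\ge4D+4L$, and fix a rose $X_0\in\Far$. Consider a word
\[
w=\phi^{j_0}\psi^{k_1}\phi^{j_1}\cdots\psi^{k_r}\phi^{j_r},\qquad r\ge1,\quad j_i\ne0,\quad k_i\in n\Z\smallsetminus\{0\}.
\]
Any reduced word in $\phi,\psi^n$ that involves $\psi^n$ takes this form after multiplying by $\phi$ at one or both ends if necessary. That changes the displacement of $X_0$ by a bounded amount. Put $g_i=\phi^{j_0}\psi^{k_1}\cdots\phi^{j_{i-1}}$, so that $g_{r+1}=w$. For $1\le i\le r$, say that $X$ is \emph{before $i$} if $g_i^{-1}X\in\Near$, and \emph{past $i$} if $\psi^{-k_i}g_i^{-1}X\in\Near$. These conditions exclude each other, since $|k_i|>2D$.

We have $\psi^{-k_i}g_i^{-1}=\phi^{j_i}g_{i+1}^{-1}$. So by Lemma~\ref{lem:pp}, for $i<r$ every tree is past $i$ or before $i+1$. The same lemma shows that $X_0$ is before $1$ and $wX_0$ is past $r$. Hence $X_0$ is before every $i$, and $wX_0$ is past every $i$.

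Let $X_0,\dots,X_d=wX_0$ be a path in $\cR_1$, or in $\cR_2$ if $\psi$ is hyperbolic. Let $t_i$ be the first index at which the path is past $i$, and put $t_0=1$ and $t_{r+1}=d$. For $0\le i<r$, all vertices of index less than $t_i$ are before $i+1$. Comparing the values of $h\circ g_{i+1}^{-1}$ at the indices $t_i-1$ and $t_{i+1}$ gives
\[
t_{i+1}-t_i+1\ge(|k_{i+1}|-2D)/L\ge|k_{i+1}|/2L\ge2 .
\]
Summing, we get
\begin{equation}\label{eq:k}
d\ge\frac1{4L}\sum_{i=1}^r|k_i|\ge r .
\end{equation}

Now take the path in $\cR_1$, and let $B$ bound $|h_\phi|$ on $\Far$. For $0\le i\le r$, both $\phi^{j_i}g_{i+1}^{-1}X_{t_i-1}$ and $g_{i+1}^{-1}X_{t_{i+1}}$ lie in $\Far$. Comparing the values of $h_\phi\circ g_{i+1}^{-1}$ gives
\[
t_{i+1}-t_i+1\ge(|j_i|-2B)/L .
\]
Together with \eqref{eq:k}, this bounds the length of $w$ linearly in terms of $d$. For powers of $\phi$ the same bound follows directly from the Lipschitz property of $h_\phi$. So the orbit map from the free group on $\phi,\psi^n$ to $\cR_1$ is a quasi-isometric embedding. In particular $\Gamma$ is free of rank two.

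To a proper free factor, associate the set of roses in which it is represented by a sub-rose. This set has diameter at most two in $\cR_1$, since we can change first the basis of the factor and then the rest of the basis. The sets associated to nested factors intersect. We thus have an equivariant, coarsely Lipschitz map from the free factor complex to $\cR_1$. Hence $\Gamma$ embeds quasi-isometrically in the free factor complex as well. An element that is not an iwip has a finite orbit there, so it lies in $\Gamma$ only if it is trivial. This proves (1).

For (2), let $g\in\Gamma$ be an iwip that is not hyperbolic. By \cite[Theorem~4.1]{BH}, $g$ is induced by a homeomorphism of a compact surface with one boundary component. The boundary class has length at most $2N$ in some rose, and $g$ fixes it up to inversion. So $g$ has bounded orbits in $\cR_2$. If $g$ is not conjugate in $\Gamma$ to a power of $\phi$, this contradicts \eqref{eq:k} for large powers of $g$.
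\end{proof}

\section{The quadratic exponent is optimal}\label{sec:sharp}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $x_0,\dots,x_{N-1}$ be a basis of $F$. Define $\phi(x_i)=x_{i+1}$ for $i<N-1$, and $\phi(x_{N-1})=x_0x_1$. The matrix $M$ of $\phi$ on homology is primitive. Its characteristic polynomial is $x^N-x-1$, which is irreducible by \cite{Se}. For each $k\ge1$ the eigenvalues of $M^k$ are Galois conjugate and the largest one is simple. So $M^k$ has no proper non-zero invariant rational subspace, and $\phi$ is an iwip.

If $\phi$ were not hyperbolic, it would be induced by a homeomorphism of a surface with one boundary component \cite{BH}. In the non-orientable case the boundary would give an eigenvector of $M$ with eigenvalue $\pm1$. In the orientable case $M$ would preserve a symplectic form up to sign, so that $\operatorname{tr}M^{-1}=\pm\operatorname{tr}M$. But $\operatorname{tr}M=0$ and $\operatorname{tr}M^{-1}=-1$. So $\phi$ is hyperbolic.

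Let $g$ send $x_0$ to $x_0x_1$ and fix the other generators, and put $\psi=g\phi g^{-1}$. If $\phi$ and $\psi$ were not independent, then $g$ would preserve $\{\Lambda_\phi,\Lambda_{\phi^{-1}}\}$. By (L2), some non-trivial power of $g$ would be a power of $\phi$. This is impossible, because $g$ has infinite order and fixes $x_1$.

The positive words $w_j=\phi^j(x_0)$ satisfy $w_i=x_i$ for $i<N$, and $w_{j+N}=w_jw_{j+1}$. Each use of this recursion lowers the index by $N$ or by $N-1$. So $w_j$ contains $x_0$ only if $j+e\equiv0\pmod N$ for some integer $e$ with $0\le e\le j/(N-1)$. Hence for $k\ge0$ there are at most $2+k/(N-1)$ indices $i\in\{0,\dots,N-1\}$ for which $w_{i+k}$ contains $x_0$.

Our assumption on $m$ and $n$ says that $8+2(m+n)/(N-1)<N$. So for some $i$ none of $w_i$, $w_{i+m}$, $w_{i+n}$, $w_{i+m+n}$ contains $x_0$. These four words are fixed by $g$. Therefore
\[
\phi^m\psi^n(x_i)=w_{i+m+n}=\psi^n\phi^m(x_i),
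\]
and $\phi^{-m}\psi^{-n}\phi^m\psi^n$ fixes $x_i$.
\end{proof}

\begin{rem}\label{rem:three}
For three generators no bound on the exponents depends only on $N$. Let $\phi,\psi$ be independent hyperbolic iwips, let $M\ge1$, and put $\chi=\phi^{M!}\psi\phi^{-M!}$. These three hyperbolic iwips are pairwise independent. If $1\le m\le M$ and $n,l\ge1$, then $\chi^{nl}=\phi^{M!}\psi^{nl}\phi^{-M!}$ is a non-trivial relation among $\phi^m,\psi^n,\chi^l$. So these elements do not generate a free group of rank three.
\end{rem}

\end{document}
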